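# Two-sided cells in affine type $C$ with unequal parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the affine Weyl group of type $C$ of any rank, with any generic weight function. We prove that its two-sided Kazhdan–Lusztig cells are the fibers of an explicit map, computed by inserting two staircases into an affine permutation and applying the affine Robinson–Schensted correspondence of type $A$.

## 1. Introduction

This paper starts from an observation of Kim [Kim]. The affine Weyl group $W$ of type $\tilde C_n$ is the fixed subgroup of an involution $\omega$ of an affine symmetric group, from which it inherits the weights $(1,2,\dots,2,1)$. For these weights the left cells of $W$ come from type $A$, and Kim counts them with a Green polynomial. He also notes that a two-sided cell of type $A$ may break into several cells of $W$. However, $W$ has three independent weights, and $\omega$ sees only one choice of them.

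For finite Weyl groups, Bonnafé, Geck, Iancu and Lam [BGIL] conjectured how to reach the other weights, refining [Lus03, Conjecture 25.3]: insert a staircase in the middle of a signed permutation, then apply the Robinson–Schensted algorithm. Our goal is an affine version of this rule. The main theorem determines the two-sided cell of every element of $W$, in every rank and for all generic weights. To our knowledge, such a description was previously available only for $n\le2$ [Lus03, Gui].

The proof sorts the basis elements $T_w$ by the tempered series on which they concentrate as $v\to\infty$. This point of view is due to Geck [Gec] for finite groups and to Guilhot and Parkinson [GP] in affine rank two. We compute the series by a congruence modulo 2 with type $A$, and then lift the result to the Kazhdan–Lusztig basis by a 2-adic argument.

Section 2 fixes notation and states the results we quote. Section 3 defines the invariants, and Section 4 states the main theorem. Section 5 proves it assuming two propositions, which are established in Sections 6 and 7.

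## 2. Notations and definitions

### 2.1. Basic notations

For a partition $\sigma$, let $m_p(\sigma)$ be the multiplicity of $p$, let $k_p(\sigma)$ be the number of parts greater than $p$, and put $g_k(\sigma)=\sigma_1+\dots+\sigma_k$. Partitions are added row by row and ordered by dominance. Put $\delta_r=(r,r-1,\dots,1)$. We write $[P]=1$ if the statement $P$ is true, and $[P]=0$ otherwise.

### 2.2. The Hecke algebra

Let $W$ be the group of bijections of $\mathbb Z$ satisfying $w(i+2n)=w(i)+2n$ and $w(1-i)=1-w(i)$. Its simple reflections are $s_0,\dots,s_n$, where $s_i$ exchanges $i$ and $i+1$.

Let $\Gamma$ be the group of monomials in $v,v_0,v_n$. The Hecke algebra $H$ over $\mathbb Z[\Gamma]$ has quadratic relations $(T_i-v_i)(T_i+v_i^{-1})=0$, where $v_i=v$ for $0<i<n$. Put $T_w^*=T_{w^{-1}}$, and let $\langle\ ,\ \rangle$ be the bilinear form making the $T_w$ orthonormal.

The Bernstein elements $Y_i$ are determined by $Y^\mu=T_w$, where $w(i)=i+2n\mu_i$ and $0\le\mu_1\le\dots\le\mu_n$. The center $Z$ of $H$ is generated by the coefficients of
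$$\chi(u)=\prod_{i=1}^n(1-uY_i)(1-uY_i^{-1}).$$

A *weight* is a pair $L=(b,c)$ of positive real numbers. It assigns degrees $1,b,c$ to $v,v_0,v_n$. It is *generic* if none of $b,c,b+c,b-c$ is an integer.

For rational $L$, we specialize $v_0=v^b$ and $v_n=v^c$. After rescaling, this covers all positive integer weight functions of [Lus03]. We then have the Kazhdan–Lusztig basis $\{C_w\}$, where $C_w-T_w$ has negative degree, and the preorder $\le_{LR}$. The structure constants of $\{T_w\}$ have bounded degree [Lus03, 13.4].

### 2.3. Cells in affine type $A$

Let $\tilde S_N$ be the extended affine symmetric group. Let $\tilde H$ be its Hecke algebra, with parameter $\tilde v$ and Bernstein elements $\tilde Y_i$.

The *shape* $\sigma(x)\vdash N$ of $x\in\tilde S_N$ is defined as follows: $g_k(\sigma(x))$ is the largest number of residues modulo $N$ covered by $k$ sets, each $N$-periodic, on which $x$ increases. A *block* is a nonempty intersection of a left cell and a right cell.

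**Theorem 2.1** ([Shi, Lus85, Xi, BO]). *The two-sided cells of $\tilde S_N$ are the fibers of $\sigma$. Each block of shape $\sigma$ has a bijection $x\mapsto\rho(x)$ with the irreducible representations of $F_\sigma=\prod_pGL_{m_p(\sigma)}$. On the cell module, a central element $f(\tilde Y)$ acts by tensoring $\rho$ with the character obtained by evaluating $f$ at*
$$x_i(-\tilde v)^{\sigma_i-1},\ x_i(-\tilde v)^{\sigma_i-3},\ \dots,\ x_i(-\tilde v)^{1-\sigma_i}\qquad(i\ge1),$$
*where the $x_i$ are the diagonal coordinates of $F_\sigma$.*

On each block, $\rho$ is unique up to a one-dimensional twist. It is computed by the affine matrix-ball construction [CPY, KP].

### 2.4. Tempered representations

A *type* is a triple of partitions $\Theta=(\lambda^+,\lambda^-,\nu)$ of total size $n$. For $z\in Z$, let $z(\Theta)$ be the result of substituting for $Y_1,\dots,Y_n$ the elements
$$v_0v_nv^{2(j-i)}\quad((i,j)\in\lambda^+),\qquad -v_0v_n^{-1}v^{2(j-i)}\quad((i,j)\in\lambda^-),$$
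$$x_kv^{\nu_k-1},\ x_kv^{\nu_k-3},\ \dots,\ x_kv^{1-\nu_k}\quad(k\ge1).$$
The $x_k$ are variables of degree zero. Thus $z(\Theta)\in R_\Theta[\Gamma]$, where $R_\Theta$ is the character ring of $G_\Theta=\prod_pSp_{2m_p(\nu)}$.

**Theorem 2.2** ([Opd, OS]). *Let $v>1$ be real, $v_0=v^b$, $v_n=v^c$, and $b\pm c\notin\mathbb Z$.*

(a) *The central characters of the irreducible tempered modules are the $\Theta$ with all $|x_k|=1$.*

(b) *For $x$ in general position there is exactly one such module $V_{\Theta,x}$. It is induced from a discrete series representation twisted by $x$.*

(c) *We have $\langle h,1\rangle=\sum_\Theta\int\operatorname{tr}(h,V_{\Theta,x})\,d\mu_\Theta(x)$. Up to a factor independent of $x$, the measure $\mu_\Theta$ is the Weyl integration measure of $G_\Theta$ times a fixed finite product of factors $|1\pm v^dx^\beta|^{\pm2}$ with $d\ne0$.*

We also use Casselman's criterion [Opd]: a finite-dimensional module is tempered if and only if the eigenvalues of all dominant $Y^\mu$ have absolute value at most 1.

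## 3. Inserting staircases

### 3.1. The permutation $\hat w$

Fix $r,r'\ge0$. At each point $\frac12+kn$, insert into $\mathbb Z$ an interval of $|\delta_r|$ new points if $k$ is even, and of $|\delta_{r'}|$ new points if $k$ is odd. The result is a copy of $\mathbb Z$ with period
$$N=2n+|\delta_r|+|\delta_{r'}|.$$
For $w\in W$, let $w^\circ\in\tilde S_N$ act as $w$ on the old points and fix the new ones. Let $d$ act on the new intervals as the longest elements of $S_r\times\dots\times S_1$ and $S_{r'}\times\dots\times S_1$. Put $\hat w=w^\circ d$.

For $x\in B_j=\langle s_0,\dots,s_{j-1}\rangle$, let $\alpha^r(x)$ be the Robinson–Schensted shape of $\hat x$ on the window from $1-j$ to $j$. We quote two facts about it.

**(D1)** The two tableaux of this window are equivalent to the two tableaux of rank $r$ domino insertion, and have the same shape. Every pair of standard domino tableaux of a common shape, with $j$ dominoes and 2-core $\delta_r$, occurs exactly once [BGIL, Theorems 3.2 and 3.3].

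**(D2)** The shapes $\alpha^r(x)$ and $\alpha^{r+1}(x)$ differ only in boxes $(k,l)$ with $k+l\equiv r\pmod2$. Indeed, the two insertions are related by moving through cycles, which fixes the other boxes [Pie].

### 3.2. Marked partitions

Put
$$\theta_p=\begin{cases}v_0v_nv^{-r-r'-1}&p\equiv r+r'\pmod2,\\-v_0v_n^{-1}v^{r'-r}&\text{otherwise,}\end{cases}\qquad\varepsilon_p=\deg\theta_p .$$
The generic weights in the square $(r,r+1)\times(r',r'+1)$ form four triangles, distinguished by the signs of $\varepsilon_1,\varepsilon_2$. They meet at $L_0=(r+\frac12,r'+\frac12)$.

We encode a type by a partition of $N$ in which some parts carry a sign. Put $M^+=r+r'$, $M^-=r-r'-1$, and
$$\mathcal S=\{M^\pm+2+2\lambda^\pm_i-2i: i\ge1\}.$$
For each $p>0$, take a part $p^+$ if $p\in\mathcal S$, and a part $p^-$ if $-p\notin\mathcal S$. Add two unmarked copies of each part of $\nu$. The empty triple gives the partition $\delta_r+\delta_{r'}$.

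By the usual description of partitions by $\beta$-sets, this identifies types with the marked partitions of $N$ satisfying three conditions. Each size carries at most one mark of each sign; unmarked parts have even multiplicity; and, summing over marked parts $p^\eta$,
$$\sum\eta\in\{r,r+1\},\qquad\sum(-1)^{p+r+r'}\eta\in\{r',r'+1\}.\tag{3.1}$$
If $r\ge r'+2n$, then $\mathcal S$ contains every negative integer, so no mark is negative.

### 3.3. The invariants

Let $L$ be generic, and put $r=\lfloor b\rfloor$, $r'=\lfloor c\rfloor$ and $J=r+r'+2n$. Let $\hat w^{(j)}$ be formed with the staircases $\delta_j$ and $\delta_{r'}$, and let $\sigma^j$ be its shape.

**Definition 3.1.** A part $p$ of $\sigma^j$ is *tied* if its multiplicity is odd, or if the two middle entries of the highest weight of $\rho(\hat w^{(j)})$ on $GL_{m_p}$ are equal. Put $\tau_j=[p\text{ is a tied part of }\sigma^j]$. Define $\pi_p(w)\in\{0,1\}$ by
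$$\pi_p(w)\equiv k_p(\sigma^r)+k_p(\sigma^J)+\sum_{r<j<J}\tau_j+[\varepsilon_p<0]\,\tau_r\pmod2 .\tag{3.2}$$
Let $\Theta_L(w)$ be $\sigma^r$, marked as follows. If $\pi_p=1$, one copy of $p$ gets the sign of $\varepsilon_p$. If $m_p-\pi_p$ is odd, one remaining copy gets the opposite sign.

## 4. Main theorem and some remarks

### 4.1. Statement of the main theorem

**Theorem 4.1 (Main theorem).** *Let $L$ be a generic rational weight. Two elements $w,y\in W$ lie in the same two-sided cell if and only if*
$$\sigma(\hat w)=\sigma(\hat y)\qquad\text{and}\qquad\pi_p(w)=\pi_p(y)\ \text{ for all }p.$$
*The map $\Theta_L$ induces a bijection from the two-sided cells to the types. A cell is finite exactly when all its parts are marked. Moreover, $y\le_{LR}w$ implies $\sigma(\hat y)\le\sigma(\hat w)$.*

### 4.2. An example

Let $n=2$, $0<c<b<1$ and $b+c>1$. Both $s_1$ and $s_0s_2$ have shape $22$. Their shapes $\sigma^0,\dots,\sigma^4$ are, respectively,
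$$22,\ 32,\ 43,\ 541,\ 6521\qquad\text{and}\qquad22,\ 221,\ 3211,\ 43111,\ 542111 .$$
All these parts are tied, so $\pi_2(s_1)=1$ and $\pi_2(s_0s_2)=0$. The nine cells have the following representatives.

| Finite cell | Type | Infinite cell | Type |
|---|---|---|---|
| $1$ | $4^+$ | $s_0s_2$ | $2\,2$ |
| $s_2$ | $3^+1^-$ | $s_1s_2s_1$ | $2^+1\,1$ |
| $s_0$ | $3^-1^+$ | $(s_1s_2)^2$ | $1^+1^-1\,1$ |
| $s_1$ | $2^+2^-$ | $(s_0s_1)^2$ | $1\,1\,1\,1$ |
| $s_1s_0s_1$ | $2^+1^+1^-$ | | |

### 4.3. Relation to the quasisplit case

The weight of [Kim] for even period is $L_0=(\frac12,\frac12)$, where both staircases are empty. The cells $\{s_0\}$ and $\{s_2\}$ in Kim's example are the two markings of $31$ above.

We do not determine the left cells, or the cells at nongeneric weights. Nongeneric weights nevertheless drive the proof, since the comparison with type $A$ takes place at the centers $L_0$.

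## 5. Proof of the main theorem

### 5.1. Central idempotents

The following construction is an affine analogue of Rouquier's description of families as blocks [Rou]. For equal parameters, compare the completion in [Lus87].

Let $\mathfrak B$ be the ring of bounded operators on $\ell^2(W)$ with integer matrices in the standard basis $\{t_w\}$. Left multiplication, written in the basis $\{T_w\}$, embeds $H$ in $\mathfrak B[\Gamma]$. Central elements give symmetric matrices. Fix any weight $L$. The *leading part* of an expression of degree at most zero is its part of degree zero.

**Lemma 5.1.** *The operator $z\in Z$ has degree at most $\max_\Theta\deg z(\Theta)$.*

*Proof.* Put $v_0=a_0v^b$ and $v_n=a_nv^c$, with $a_0,a_n>0$ in general position, and let $v\to\infty$. The norm of $z$ grows like $v^{\deg z}$. Since $z$ is self-adjoint, Theorem 2.2(a) bounds this norm by the maximum of $|z(\Theta)|$ over all $\Theta$ and $|x_k|=1$. ∎

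Write $((\Gamma))$ for series whose degrees tend to $-\infty$. Let $\hat Z$ be the closure of $Z$ in $\prod_\Theta R_\Theta((\Gamma))$. It maps to $\mathfrak B((\Gamma))$ without increasing degrees.

Let $h_L(\Theta)$ be the decreasing list of the degrees of the $2n$ values of the $Y_i^{\pm1}$. Call the fibers of $h_L$ *clusters*.

**Lemma 5.2.** *The indicator $e_K$ of each cluster $K$ lies in $\hat Z$. The leading parts of the operators $e_K$ are complementary coordinate projections. If the top term of $z(\Theta)$ is a signed monomial of degree $d$ for every $\Theta\in K$, then $ze_K$ has an inverse of degree $-d$ in $e_K\hat Z$.*

*Proof.* Let $c_i$ be the coefficients of $\chi$, and let $h=h_L(\Theta)$. Then $\deg c_i(\Theta)\le h_1+\dots+h_i$. If $h_i>h_{i+1}$, equality holds and the top term is a signed monomial, because the $x_k$ cancel in pairs.

Treat the clusters in decreasing order of the Euclidean norm of $h$. Let $e$ be the complement of the idempotents already constructed, and let $K$ be the next cluster. Every other remaining cluster has $h\cdot h'<h\cdot h$.

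Take $z=\prod c_i^{a_i}$ over the $i$ with $h_i>h_{i+1}$, with exponents nearly proportional to $h_i-h_{i+1}$. Its top terms $\gamma_\Theta$, for $\Theta\in K$, have greater degree than its values on the other remaining clusters. Hence
$$y=e\Big(1-\prod_{\Theta\in K}(1-z/\gamma_\Theta)\Big)$$
differs from $e_K$ by terms of negative degree. Iterating $y\mapsto3y^2-2y^3$ converges to $e_K$.

For $z$ as in the last assertion, $e_K\prod(1-z/\gamma_\Theta)$ has negative degree. A geometric series gives the inverse.

The leading part $P$ of $e_K$ is a symmetric idempotent matrix, with entries Laurent polynomials in the monomials of degree zero. These entries are bounded at all positive real values, so they are constant. They are integers, and $P_{ww}=\sum_yP_{wy}^2$, so $P$ is diagonal. ∎

Thus each $w$ belongs to one cluster, and we can write $h_L(w)$.

We will often move $L$ slightly. An element of $\hat Z$ of degree at most zero has the same leading parts as some $y\in Z$. The remaining terms of $y$ and of the $y(\Theta)$ involve finitely many monomials, whose degrees stay negative near $L$. Applying this to $e_K$ shows that, for $L'$ near $L$, we have $h_{L'}(w)=h_{L'}(\Theta)$ for some $\Theta$ in the $L$-cluster of $w$. In particular, $h_L(w)$ is continuous in $L$.

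For generic $L$, the numbers $\pm b\pm c$ are nonintegral and distinct modulo 2, so each cluster is a single type. We call it the *spectral type* of $w$. It is constant on each triangle. Let $X_\Theta$ be the set of elements of spectral type $\Theta$.

### 5.2. Reduction to two propositions

Put $\phi(y)=(1-uy)/(1-u/y)$. The quotient $\chi(vu)/\chi(u/v)$ telescopes along the rows of a type. Multiplying it by the product below for the empty triple gives a series $Q(u)=\sum q_ku^k\in Z[[u]]$ with
$$Q(\Theta)=\phi(\theta_0^{-1})^{[0\notin\mathcal S]}\prod_{p^\eta\text{ marked}}\phi(\theta_p^\eta v^p)\prod_k\phi(x_kv^{\nu_k})\phi(x_k^{-1}v^{\nu_k}).\tag{5.1}$$

For generic $L$, suitable ratios of the $q_k$, rescaled by monomials, have as leading parts the elementary symmetric functions of $\{x_k^{\pm1}:\nu_k=p\}$. These generate $R_\Theta$. Hence $R_\Theta$ acts on $\mathbb Z[X_\Theta]$ by leading parts. This action is locally constant in $L$, so it depends only on the triangle.

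At $L_0$, formula (5.1) shows that a cluster consists of all types with one underlying partition $\sigma$. Put $k=k_p(\sigma)$, and let $E_{p,j}$ be the leading part of the operator
$$(-1)^jv^{-jp}q_{k+j}q_k^{-1}e_\sigma .$$
On a type $\Theta$, the corresponding leading part is the $j$-th elementary symmetric function of
$$\{\theta_p^\eta:p^\eta\text{ is marked}\}\cup\{x_i^{\pm1}:\nu_i=p\}.\tag{5.2}$$

A *block of $W$* is a nonempty preimage of a block under $w\mapsto\hat w$.

**Proposition 5.3.** *At $L_0$, the cluster of $w$ is $\sigma(\hat w)$.*

*Each block of $W$ is a product, over the part sizes $p$, of sets of configurations $\{l_1>\dots>l_k>0\}$, where $k=\lfloor m_p/2\rfloor$. In each factor the entries range over either $\mathbb Z$ or $\mathbb Z+\frac12$, and over $\mathbb Z$ if $m_p$ is odd. For even $m_p$, the part $p$ is tied exactly when $l_k=\frac12$. If $\rho(\hat w)$ is one-dimensional, all the configurations of $w$ are minimal.*

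*After setting all $\theta_p=1$ and reducing modulo 2, the operators $E_{p,j}$ preserve blocks. The series $\sum_jE_{p,j}u^j$ acts on the $p$-th factor by*
$$(1+u)^{m_p-2k}\prod_{i=1}^k(1+uz_i+u^2).\tag{5.3}$$
*Here $z_i$ is the sum of the moves $l_i\mapsto l_i+1$ and $l_i\mapsto|l_i-1|$. Final configurations with a zero or repeated entry are discarded.*

Next let $b\in(r,r+1)$ be rational. We use the following consequences of the seminormal form [BGIL, §2.1]. Over integral series in descending powers of $v$, the algebra $H(B_j)$ is a product of matrix algebras. Each factor has matrix units $e_{ST}$, with $e_{SS}$ self-adjoint, and a number $a$ such that the $v^ae_{ST}$ have degree zero and distinct leading parts $\pm t_y$. The elements $y$ belonging to one factor lie in one two-sided cell.

**Proposition 5.4.** *The factors of $H(B_j)$ correspond in this way to the fibers of $\alpha^r$. Write $e_\alpha$ for their central idempotents. The $C_x$ with $\alpha^r(x)\le\alpha$ span an ideal, which is killed by $e_\beta$ unless $\beta\le\alpha$.*

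### 5.3. Computing the spectral type

Move $L$ slightly from $L_0$. By (5.2) and Lemma 5.1, $E_{p,j}$ has degree at most $|\varepsilon_p|$ in every direction. It therefore involves only the monomials $\theta_p,1,\theta_p^{-1}$. Taking top terms gives
$$E_{p,1}=\theta_p\Pi_p^++B_p+\theta_p^{-1}\Pi_p^- .\tag{5.4}$$
Here $\Pi_p^\pm$ is the coordinate projection onto the elements whose spectral type contains $p^\pm$ when $\pm\varepsilon_p>0$. We also regard $\Pi_p^\pm$ as a subset of $W$.

Let $\ell_0(w)$ count the occurrences of $s_0$ in a reduced word. The automorphism $v_0\mapsto-v_0$, $T_0\mapsto-T_0$ negates every $Y_i$ and $\theta_p$. It gives the following *parity rule*: the exponents of $\theta_p$ in the $(w,y)$ entry of $E_{p,j}$ are congruent to $j+\ell_0(w)+\ell_0(y)$ modulo 2.

In particular, $B_p$ has zero diagonal. Comparison with (5.3) yields
$$[w\in\Pi_p^+]+[w\in\Pi_p^-]\equiv[p\text{ is tied}]\pmod2 .\tag{5.5}$$

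**Lemma 5.5.** *The spectral type of $w$ is $\Theta_L(w)$.*

*Proof.* Let $u_j^\pm=[w\in\Pi_p^\pm]$, computed at $(j+\frac12,r'+\frac12)$. Approach the weight $(j+1,r'+\frac12)$ from the left and from the right.

By (5.1), $h_L(w)$ determines the multiset of those numbers $p'+\eta\varepsilon_{p'}$ which exceed 1. Here $p'$ runs over the parts, and $\eta=0$ for an unmarked part. The normalization by the empty triple is the same on both sides: it contributes $b+c-1,b+c-3,\dots$ and $|b-c|-1,|b-c|-3,\dots$.

Count the numbers greater than $p$, and use continuity. Together with (5.5) and the absence of negative marks at $J$, this gives
$$k_p(\sigma^j)+u_j^+=k_p(\sigma^{j+1})+u_{j+1}^-,\qquad u_j^++u_j^-\equiv\tau_j,\qquad u_J^-=0.\tag{5.6}$$
Summing modulo 2 shows that $u_r^\pm=\pi_p(w)$ when $\pm\varepsilon_p>0$. The other mark is determined by the parity of $m_p$. ∎

Call a block *clean* if it meets no intersection $\Pi_p^+\cap\Pi_p^-$.

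**Lemma 5.6.** (a) *Within a block, the elements for which $p$ is tied all lie in $\Pi_p^+$ or all lie in $\Pi_p^-$.*

(b) *A block containing an element with every part tied is clean.*

(c) *A nonempty intersection of a clean block with $X_\Theta$ spans, modulo 2, a copy of $R_\Theta/2$ with its basis of irreducible characters. Its minimal element corresponds to $1$.*

*Proof.* Suppose that $z(\Theta)$ and $zt_y$ have degree at most zero, and that $w\in X_\Theta$. The identity
$$\langle ze_\Theta t_w,t_y\rangle=\langle e_\Theta t_w,zt_y\rangle\tag{5.7}$$
shows that the leading part of $z(\Theta)$ acts with $(y,w)$ entry equal to the leading part of $z_{yw}$. Apply this to approximations of $E_{p,1}-\theta_p^{\pm1}$. Using (5.2), we obtain
$$E_{p,2}=\theta_p\Pi_p^+B_p\Pi_p^++B_p'+\theta_p^{-1}\Pi_p^-B_p\Pi_p^-$$
for an integer matrix $B_p'$.

Call $w,y$ *$p$-adjacent* if they differ by moving one entry of the $p$-th configuration by 1. By (5.3), this is equivalent to $(B_p)_{wy}$ being odd. The parity rule then gives $(B'_p)_{wy}=0$. The coefficient of $u^2$ in (5.3) now gives
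$$[w,y\in\Pi_p^+]+[w,y\in\Pi_p^-]\equiv[p\text{ is tied for both}]\pmod2.\tag{5.8}$$

For $p'\ne p$, take the coefficient of $\theta_p$ in $[E_{p,1},E_{p',1}]=0$. It says that $[\Pi_p^+,B_{p'}]$ is zero or equals $[\Pi_{p'}^+,B_p]$. Reducing modulo 2 shows that $p'$-adjacency preserves membership in $\Pi_p^+$. The tied configurations are connected under adjacency, so (a) follows from this, (5.5) and (5.8).

For (b), suppose that $w\in\Pi_p^+\cap\Pi_p^-$. Then $m_p=2k$, the entries $l_i$ are half-integers, and $l_k>\frac12$.

If $k=1$, the proof of Lemma 5.1 bounds the norm of $E_{p,1}$ by $|\theta_p+\theta_p^{-1}|$. Its diagonal entry at $w$ attains this bound, so the rest of that column vanishes. This contradicts (5.3).

If $k\ge2$, choose $w$ with $\sum l_i$ minimal. By (5.8), $l_k\ge\frac52$. Obtain $y$ by lowering $l_k$ and $l_{k-1}$ by 1. Minimality and (5.5) show that neither $y$ nor an intermediate configuration lies in $\Pi_p^+$. The coefficient of $\theta_p$ in $[E_{p,1},E_{p,2}]=0$ gives
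$$(B'_p)_{yw}=\sum_{x\in\Pi_p^+}(B_p)_{yx}(B_p)_{xw}.$$
The right side is even, whereas the left side is odd by (5.3).

For (c), assume $\varepsilon_p>0$; the other case is symmetric. The $j$-th elementary symmetric function of the variables $x_i^{\pm1}$ in (5.2) acts by the coefficient of $\theta_p$ in $E_{p,j+1}$ if $\Theta$ contains $p^+$. Otherwise it acts by the constant coefficient of $E_{p,j}$, compressed to $X_\Theta$, by (5.7).

Cleanness and the parity rule identify these coefficients in (5.3). In the first case we keep the terms using the move $\frac12\mapsto\frac12$, or the term $u$ of the first factor. In the second case we keep the other terms. By (a), the intersection with $X_\Theta$ is a product of sets consisting of all, all tied, or all untied configurations. In every case the movable entries take steps $\pm1$ on a half-line, and collisions and exits are discarded. By Weyl's formula, this is multiplication of symplectic characters. ∎

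### 5.4. Finite parabolic subgroups

Omitting $s_j$ gives a parabolic subgroup $W_I=B_j\times B_{n-j}$. An element $y\in W_I$ has two shapes $\alpha,\alpha'$, with 2-cores $\delta_r,\delta_{r'}$, and $\sigma(\hat y)=\alpha+\alpha'$.

The representation $\rho(\hat y)$ is one-dimensional, because basis elements of the asymptotic ring of a finite symmetric group are matrix units. Thus every part is tied.

Give row $k$ the sign $\eta_k=(-1)^{\alpha_k+k-1+r}$. These signs alternate along equal rows of $\alpha+\alpha'$. Their sum over the rows of $\alpha+\alpha'$ is unchanged by removing a domino from $\alpha$. Evaluating it on staircases shows that the two conditions on 2-cores are equivalent to (3.1) for the signs $\eta_k$.

**Lemma 5.7.** *We have $y\in\Pi_p^\eta$, where $\eta$ is the sign of the first row of length $p$ in $\alpha+\alpha'$.*

*Proof.* We check that these values solve (5.6), which has at most one solution in $\{0,1\}$. By (D2), the sequence $\sigma_k+\eta_k/2$ for one staircase equals the sequence $\sigma_k-\eta_k/2$ for the next. Both sides of the first equation of (5.6) count the initial terms of this sequence exceeding $p$.

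The second equation holds because all parts are tied.

For the third, mark the first row of each length if its sign is negative, and the last if its sign is positive. This gives a type by (3.1). At $J$ it has no negative mark. ∎

Choose a total order $\prec$ on types in which smaller partitions come first and, for a fixed partition, fewer marks come first. Write $e_{\alpha,\alpha'}$ for the central idempotents of $H_I$, and $\mathbf c_{\alpha,\alpha'}\subset W_I$ for the corresponding sets.

**Lemma 5.8.** *Fix a generic rational $L$ and a type $\Theta$. There are $I,\alpha,\alpha'$ such that $\mathbf c=\mathbf c_{\alpha,\alpha'}$ lies in $X_\Theta$ and the following hold.*

(a) *If $\beta\le\alpha$, $\beta'\le\alpha'$ and $e_{\beta,\beta'}e_{\Theta'}\ne0$, then $\Theta'\preceq\Theta$. Equality requires $(\beta,\beta')=(\alpha,\alpha')$.*

(b) *The elements of $X_\Theta$ whose left and right $W_I$-components both lie in $\mathbf c$ span, modulo 2, the $R_\Theta$-module generated by $\mathbf c$.*

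(c) *The elements of $X_\Theta$ whose right component lies in $\mathbf c$ form the intersection of $X_\Theta$ with a union of clean blocks.*

*Proof.* Let $\sigma$ underlie $\Theta$. Prescribe the sign of the first row of length $p$ as follows. Use the mark if $m_p$ is odd, the sign of $\varepsilon_p$ if there are two marks, and the opposite sign if there are none. This prescribes the parities of the $\alpha_k$.

Choose $\alpha$ with these parities and with $\alpha_k-\alpha_{k+1}\in\{0,1\}$. Then $\alpha'=\sigma-\alpha$ is a partition, and (3.1) gives the required 2-cores. By (D1) and Lemma 5.7, $\mathbf c$ is a nonempty subset of $X_\Theta$.

Suppose $e_{\beta,\beta'}e_{\Theta'}\ne0$. Left and right multiplication by $e_{\beta,\beta'}$, and multiplication by $e_{\Theta'}$, are commuting idempotents with diagonal leading parts. Their product is nonzero. Hence some $w\in X_{\Theta'}$ has both components in $\mathbf c_{\beta,\beta'}$. The definition of shape gives $\sigma(\hat w)\le\beta+\beta'$.

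If $\sigma(\hat w)=\sigma$, then $(\beta,\beta')=(\alpha,\alpha')$. Moreover, $\hat w$ lies in the left cell of its right component and the right cell of its left component. By (D1), $w$ shares a block with some $y\in\mathbf c$. This block is clean, and $y$ is its minimal element. Lemma 5.6 shows that $\Theta'$ is obtained from the type of $y$ by erasing pairs of marks. This proves (a) and (b).

The last conclusion holds in each of the four triangles. So if $w$ has shape $\sigma$ and right component in $\mathbf c$, then $w\in\Pi_p^\pm$ implies $\mathbf c\subset\Pi_p^\pm$. Thus $w$ does not lie in both sets. The shapes of the right component depend only on the left cell of $\hat w$, which gives (c). ∎

### 5.5. The Kazhdan–Lusztig basis

Specialize at a generic rational $L$. Let $\hat H$ be the completion of $H$ with respect to degree. It is a ring, since the structure constants have bounded degree. We prove by induction on $\Theta$ that
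$$e_{\Theta'}C_w=0\qquad(w\in X_\Theta,\ \Theta'\succ\Theta).\tag{5.9}$$

Put $e_{\succeq}=\sum_{\Theta'\succeq\Theta}e_{\Theta'}$. For $w$ of type $\succeq\Theta$, the element $e_\succeq C_w$ has leading part $t_w$. By induction, the annihilator $H_\prec$ of $e_\succeq$ in $H$ is therefore spanned by the $C_w$ of type $\prec\Theta$.

Choose $I$ and $\mathbf c$ as in Lemma 5.8, with matrix units $e_{ST}$ and exponent $a$. Put $R=R_\Theta$ and $\mathcal J=\mathbb Z[X_\Theta]$. Let $\mathcal M$ and $\mathcal N$ be the parts of degree at most zero in $e_\Theta\hat He_{11}$ and $e_\Theta e_{11}\hat He_{11}$. Let $M\subset\mathcal J$ consist of the leading parts of $\mathcal M$.

**Step 1: an $R$-valued form.** For $f\in R$, the Plancherel formula gives
$$\langle ft_w,t_y\rangle=\lim_{v\to\infty}\int f(x)\operatorname{tr}(T_wT_y^*,V_{\Theta,x})\,d\mu_\Theta(x).$$
The trace is a Laurent polynomial in $x$ whose degree is bounded independently of $v$. The measures integrated against $f$ have total variation at most 1. By Theorem 2.2(c), their limit is a polynomial times the Weyl measure.

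Hence the sum over irreducible characters
$$(\xi,\eta)=\sum_f\langle f\xi,\eta\rangle f$$
is finite, and defines an $R$-bilinear form on $\mathcal J$. It is nondegenerate on both $\mathcal J$ and $\mathcal J/2$, so these modules are torsion-free over $R$ and $R/2$, respectively.

By Lemmas 5.6(c) and 5.8(c), $M/2$ is an orthogonal summand of a finite orthogonal sum of copies of $R/2$. Thus it is projective, and its form is unimodular.

**Step 2: a degree bound.** Let $\mathcal N_0$ consist of the elements $v^aze_{11}$, with $z\in e_\Theta\hat Z$ of degree at most zero. Lemma 5.8(b) and completeness give $\mathcal N=\mathcal N_0+2^k\mathcal N$ for every $k$.

Let $\xi,\eta\in\mathcal M$ and $\zeta\in\mathcal N$. Then $\deg\xi\zeta\le a$. This is clear for $\zeta\in\mathcal N_0$. In general, the coefficients of higher degree are divisible by every $2^k$, so they vanish.

By adjunction, $\deg\xi^*\eta\le a$. The identity
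$$\langle\xi\eta^*,\xi'\eta'^*\rangle=\langle\xi'^*\xi,\eta'^*\eta\rangle\tag{5.10}$$
then gives $\deg\xi\eta^*\le a$.

Taking the leading part of $v^{-a}\xi\eta^*$ defines a map $M\otimes_RM\to\mathcal J$. Let $\Lambda$ be its image. Pairing with $\mathcal N_0$ shows that $v^{-a}\xi^*\eta$ and $(\xi,\eta)v^ae_{11}$ have the same leading part modulo 2. By (5.10), the map preserves the forms modulo 2. Its source is unimodular, so it is a split injection modulo 2. In particular,
$$\Lambda\cap2\mathcal J=2\Lambda.\tag{5.11}$$

**Step 3: bar-invariant lifts.** Let $\mathfrak a\subset H_I$ be the ideal spanned by the $C_y$ with shapes at most $(\alpha,\alpha')$. Let $\mathfrak a'$ be the ideal obtained by omitting $\mathbf c$. By Proposition 5.4 and Lemma 5.8(a), multiplication defines a map
$$H\otimes_{H_I}(\mathfrak a/\mathfrak a')\otimes_{H_I}H\longrightarrow H/H_\prec$$
whose image is killed by every $e_{\Theta'}$ with $\Theta'\succ\Theta$.

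The source has a basis $T_u\otimes C_y\otimes T_{u'}$, with $y\in\mathbf c$ and $u,u'$ minimal coset representatives. Its bar involution is unitriangular with respect to $\ell(u)+\ell(u')$. The Kazhdan–Lusztig construction therefore gives a bar-invariant basis differing from this one by terms of negative degree.

The elements $e_\Theta T_uv^ae_{S1}$ span $\mathcal M$ topologically. So, by Step 2, the elements $e_\Theta T_uC_yT_{u'}$ have degree at most zero, and their leading parts span $\Lambda$.

The image of each bar-invariant basis element thus has bar-invariant coefficients of degree at most zero in the basis $\{C_w\}$. These coefficients are integers. We conclude that the image of the map is spanned by
$$\sum_w\lambda_wC_w\qquad\Big(\sum_w\lambda_wt_w\in\Lambda\Big).\tag{5.12}$$

**Step 4: $\Lambda+2\mathcal J=\mathcal J$.** The algebra $e_\Theta H$ is finite and torsion-free over the image of $Z$. We claim that its generic fiber has only one simple module over an algebraic closure.

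For dominant $\mu$, the element $e_\Theta Y^\mu$ is killed by a polynomial $P_+P_-$ with central coefficients. Its roots have the form $\pm v^dx^\beta$; we put those with $d>0$ in $P_+$ and the others in $P_-$.

If $P_+(Y^\mu)\xi=0$, then $\xi$ is a combination of the $Y^{k\mu}\xi$, for $k\ge1$, with central coefficients of negative degree. Iterating, and using the bound on structure constants, gives $\xi=0$. Hence $P_-(Y^\mu)e_\Theta=0$.

Embed the coefficient field in $\mathbb C$, with $v>1$ and $|x_k|=1$ algebraically independent. By Casselman's criterion, every simple module of the generic fiber becomes tempered. Theorem 2.2(b) proves the claim.

The nonzero idempotent $e_\Theta e_{\alpha,\alpha'}$ consequently generates the unit ideal of the generic fiber. So $ze_\Theta H\subset e_\Theta H\mathfrak aH$ for some central $z$ with $z(\Theta)\ne0$. Taking top terms in (5.12) gives $f\mathcal J\subset\Lambda$ for some nonzero $f\in R$.

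By (5.11), we may assume that $f\not\equiv0$ modulo 2. A complement of $\Lambda/2$ in $\mathcal J/2$ is then killed by $f$. It vanishes by Step 1.

**Step 5: conclusion.** Let $\Theta'\succ\Theta$. The homomorphism $\mathcal J\to\hat H$ sending $t_w$ to $e_{\Theta'}C_w$ kills $\Lambda$, by Step 3. By Step 4, its image lies in $2^k\hat H$ for every $k$. It is zero, which proves (5.9).

The $C_w$ of type $\preceq\Theta$ therefore span an ideal, and $X_\Theta$ is a union of two-sided cells. Since $\prec$ may refine dominance in any way, we also obtain the assertion about $\le_{LR}$.

It remains to show that $X_\Theta$ is one cell. Let $w\in X_\Theta$. By Step 4, $t_w$ occurs in the leading part of some $v^{-a}\xi\eta^*$. By (5.12), $w\le_{LR}y$ for some $y\in\mathbf c$.

Conversely, $v^{-2a}\xi^*C_w\eta$ has degree at most zero by Step 2. Its pairing with $v^ae_{11}$ has nonzero constant term, so its leading part involves an element $y'\in\mathbf c$. It lies in the closed span of the $C_x$ with $x\le_{LR}w$. Hence $y'\le_{LR}w$. Since $\mathbf c$ lies in one cell, so does $X_\Theta$.

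Finally, $\mathcal J/2$ is a nonzero finitely generated torsion-free $R/2$-module. Thus $X_\Theta$ is finite exactly when $\nu$ is empty. Together with Lemma 5.5, this proves Theorem 4.1. ∎

## 6. Proof of Proposition 5.3: reduction modulo 2

We use a Brauer homomorphism, an idea applied to Hecke algebras by Treumann and Venkatesh [TV]. Staircases are suited to it because their Specht modules are projective in characteristic 2.

### 6.1. The Brauer quotient

Specialize $v=\tilde v^2$, $v_0=\tilde v^{2r+1}$, $v_n=\tilde v^{2r'+1}$, and put $\mathbb k=\mathbb F_2((\tilde v^{-1}))$. Let $\omega$ be induced by the reflection of the enlarged line about $\frac12$.

Let $\mathfrak S=S_{|\delta_r|}\times S_{|\delta_{r'}|}$ permute the new intervals, and let $w_*$ be its longest element. Let $e_\delta$ be the central idempotent of $H(\mathfrak S)$ for $(\delta_r,\delta_{r'})$. It is defined over $\mathbb Z((\tilde v^{-1}))$, and a multiple $e$ of $e_\delta C_d$ is a primitive idempotent. After rescaling by a fixed power of $\tilde v$, the element $eT_{w^\circ}$ has leading part $t_{\hat w}$.

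The automorphism $\omega'=\operatorname{Ad}(T_{w_*}^{-1})\circ\omega$ is trivial on $H(\mathfrak S)$. It is an involution of $e\tilde He$, since $T_{w_*}^2$ acts on $e$ by a scalar. Put $A=e\tilde H_{\mathbb k}e$ and
$$\operatorname{Br}(A)=A^{\omega'}/(1+\omega')A.$$

**Lemma 6.1.** *The assignment $T_w\mapsto eT_{w^\circ}$ is an isomorphism $H_{\mathbb k}\to\operatorname{Br}(A)$.*

*Proof.* Decompose $A$ by double cosets of $\mathfrak S$. Only $\omega$-stable cosets contribute. Let $x$ be the minimal element of such a coset, and let $P=\mathfrak S\cap x\mathfrak Sx^{-1}$. This is an $\omega$-stable parabolic subgroup.

Suppose $P\ne\mathfrak S$. We construct $h\in e_\delta H(\mathfrak S)$, commuting with $H(P)$, such that $h+\omega(h)=e_\delta$.

All hook lengths of a staircase are odd. So $e_\delta$ is defined over the localization of $\mathbb F_2[\tilde v]$ at $\tilde v=1$, where it reduces to a block of defect zero. By Higman's criterion, its reduction is a sum $\sum_ggag^{-1}$ over $P\rtimes\langle w_*\rangle$. Lift $a$ and put $h_0=\sum_{g\in P}T_gaT_{g^{-1}}$. This commutes with $H(P)$, and $h_0+\omega(h_0)$ is an invariant unit of $e_\delta H(\mathfrak S)$. Take $h=h_0(h_0+\omega(h_0))^{-1}$.

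The formula $\psi(yT_xy')=yhT_xy'$ defines an operator on the summand of $A$ belonging to $x$. It satisfies $\psi+\omega'\psi\omega'=1$. Hence this summand contributes nothing.

If $P=\mathfrak S$, then $x$ fixes the new intervals pointwise, since it commutes with the reflections about their centers. Thus $x=w^\circ$ for some $w$. The $eT_{w^\circ}$ therefore form a basis of $\operatorname{Br}(A)$.

The map $w\mapsto w^\circ$ preserves additivity of lengths, so only the quadratic relations remain. For $0<i<n$, the element $s_i^\circ$ is a product of two commuting reflections exchanged by $\omega$. The relation follows by squaring.

For $s_0$, the square of $eT_{s_0^\circ}$ is a combination of $e$ and $eT_{s_0^\circ}$. Consider the two representations of $H(S_{|\delta_r|+2})$ obtained by adding a domino to $\delta_r$. Each contains $\delta_r$ once. They give $\omega'$-invariant characters, which vanish on the image of $1+\omega'$.

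The full twist acts through the sum of contents. Hence $T_{s_0^\circ}$ has the two values $\tilde v^{\pm(2r+1)}$ modulo 2, which gives the required relation. The same argument applies to $s_n$. ∎

### 6.2. The center

Put $\tilde\chi(u)=\prod_{i=1}^N(1-u\tilde Y_i)(1-u\tilde Y_i^{-1})$, and write
$$\tilde Q(u)=\tilde\chi(\tilde vu)/\tilde\chi(u/\tilde v)=\sum\tilde q_ku^k.$$

**Lemma 6.2.** *The image of $e\tilde Q(u)$ in $H_{\mathbb k}[[u]]$ is $Q(u^2)$.*

*Proof.* Let $g=w^\circ$, where $w$ is the translation by $(1,2,\dots,n)$. Its centralizer is $\mathbb Z^{2n}\times\tilde S_{N-2n}$. The Hecke algebra of this Levi subgroup embeds in $\tilde H$ by
$$T_x\longmapsto T_{g^k}^{-1}T_{g^kx}\qquad(k\gg0),$$
compatibly with Bernstein's description of the centers. This is conjugate to the standard parabolic embedding [BK]. It commutes with $\omega$ and is the identity on $H(\mathfrak S)$.

The factors of $\tilde\chi$ coming from $\mathbb Z^{2n}$ are exchanged in pairs by $\omega$. Each pair has image $1-u^2Y_i^{\pm1}$, so together they give $\chi(u^2)$.

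By the double coset argument of Lemma 6.1 with $n=0$, the remaining factor has scalar image. To find this scalar, take the module of $H(\tilde S_{N-2n})$ induced from the trivial characters of Levi factors of sizes $\delta_r+\delta_{r'}$. Its character is $\omega$-invariant. Its $e$-part has dimension one, namely the multiplicity of the highest weight $\delta_r+\delta_{r'}$ in the tensor product of the two staircase representations of a general linear group.

The scalar can therefore be read from the central character of this module. Its contribution to $\tilde Q$ is the normalizing factor of $Q(u^2)$, reduced modulo 2. ∎

### 6.3. Proof of Proposition 5.3

Section 5.1 applies to $\tilde H$, whose tempered central characters are those of Theorem 2.1 with $|x_i|=1$. Leading parts are the same in the bases $T_x$ and $C_x$. Hence the resulting idempotent $\tilde e_\sigma$ has leading part the projection onto the cell $\sigma$. Leading parts of central elements act on that cell through the character ring of $F_\sigma$. The ratios used in Section 5.2, applied to $\prod(1-u\tilde Y_i)$, show that all characters occur.

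Let $\tilde z$ be an $\omega$-invariant central element, with image $z\in H_{\mathbb k}$. Then
$$z_{yw}\equiv\frac{\langle\tilde z\,eT_{w^\circ},eT_{y^\circ}\rangle}{\langle e,e\rangle}\pmod2 .\tag{6.1}$$
So $\tilde z\mapsto z$ does not increase degrees and extends to the completions. The leading matrix of $z$ is the submatrix of the leading matrix of $\tilde z$ indexed by the elements $\hat w$.

Let $e'_\sigma$ be the image of $\tilde e_\sigma$. On both $e_\sigma$ and $e'_\sigma$, the element $q_k$ has degree at most $g_k(\sigma)$. If $\sigma_k>\sigma_{k+1}$, it has an inverse there of degree at most $-g_k(\sigma)$.

Given two distinct partitions, one of them has such an index $k$ at which its $g_k$ is the larger. Inserting high powers of $q_k$ and its inverse shows that $e_\sigma e'_{\sigma'}=0$ for $\sigma\ne\sigma'$. Both families sum to 1, so $e'_\sigma\equiv e_\sigma$. By (6.1), the cluster of $w$ is $\sigma(\hat w)$.

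Fix a block containing some $\hat w$. In characteristic zero, $\omega'$ is an isometry of $e\tilde He$, so its leading part is a signed permutation. It fixes every $t_{\hat w}$ and acts on the center by duality. It therefore preserves our block, acting by $\rho\mapsto\rho^*\otimes\kappa$ for a one-dimensional character $\kappa$. Let $\mathcal F$ be its fixed set.

For $\rho\in\mathcal F$, center its highest weight on $GL_m$, add $(\frac{m-1}2,\dots,\frac{1-m}2)$, and keep the positive entries $l_i$. This identifies $\mathcal F$ with the configurations in the proposition.

By Jantzen's twining character formula [Jan], the twining character of this factor is $\det(y_i^{l_j}-y_i^{-l_j})$ divided by a fixed denominator. The twining character of $\bigwedge^j\otimes(\bigwedge^j)^*$ is the $j$-th elementary symmetric function of the $y_i^{\pm1}$, together with $1$ if $m$ is odd. The trace of an involution is congruent to the dimension modulo 2. So Lemma 6.2 gives (5.3) on $\mathcal F$.

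It remains to show that the set $\mathcal F'$ of elements $\hat w$ in the block is all of $\mathcal F$. By (5.3), $\mathbb F_2[\mathcal F]$ is free of rank one over a polynomial ring $\mathcal R$ acting by symmetric matrices. By (6.1), compression to $\mathcal F'$ is multiplicative.

Suppose $\mathcal F'\ne\mathcal F$. Since the configurations are connected under adjacency, there are $x\in\mathcal F'$ and $f\in\mathcal R$ such that the part $\xi$ of $ft_x$ outside $\mathcal F'$ is nonzero. Multiplicativity gives $\xi\perp\mathcal Rt_x$.

Write $\xi=f_1\xi_0$ and $t_x=f_2\xi_0$, where $\xi_0$ generates the module. Then the nonzero vector $f_1f_2\xi_0$ is orthogonal to the whole module. This is impossible. ∎

## 7. Proof of Proposition 5.4: finite type

### 7.1. Shapes

Apply Lemma 6.1 to the central idempotents of $H(S_{2j+|\delta_r|})$. Their images are orthogonal central idempotents of $H(B_j)_{\mathbb k}$. As in (6.1), their leading parts project onto the fibers of $\alpha^r$.

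By (D1), the number of nonempty fibers is the number of bipartitions of $j$. So the nonzero images are the primitive central idempotents. Their leading parts are constant for $b\in(r,r+1)$, which proves the first assertion.

Let $w_0$ be the longest element of $B_j$, and let $\kappa_b(E)$ be the degree of the monomial by which $T_{w_0}^2$ acts on an irreducible representation $E$. Comparing full twists under Lemma 6.1 also gives
$$\kappa_{r+1/2}(E_\alpha)=\text{constant}-\sum_{(k,l)\in\alpha}(l-k).\tag{7.1}$$

### 7.2. The degree of an ideal

Work with $H(B_j)$ over $\mathbb Q[v^{\pm1},v_0^{\pm1}]$. For a set $U$ of irreducible representations, let $\mathfrak i_U$ be the ideal of elements acting by zero outside $U$. It is reflexive, hence free over this ring, and it is bar-stable.

Let $D_U$ be the exterior product of a basis. Multiplying by a square root of a monomial, we arrange that $\overline{D_U}=\pm D_U$. Put
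$$\Delta_U=\langle D_U,D_U\rangle,\qquad d_b(U)=\deg D_U=\tfrac12\deg\Delta_U.$$

For irrational $b$, we have $d_b(U)=0$ if and only if $\mathfrak i_U$ is spanned by Kazhdan–Lusztig elements. Indeed, if $d_b(U)=0$, the coordinates of $D_U$ in that basis are constants. Then $\mathfrak i_U$ is spanned by constant combinations of the $C_x$. The central idempotent of $U$ has diagonal leading part, so these combinations form a coordinate subspace. The converse is clear.

Every prime factor of $\Delta_U$ divides a Schur element. It is therefore a polynomial in $v$, or has the form $1+v_0^2v^{2k}$. Thus $d_b(U)$ is continuous in $b$, and linear between consecutive integers.

Call $U$ *closed at $b$* if $E\in U$ and $\kappa_b(E')>\kappa_b(E)$ imply $E'\in U$.

**Lemma 7.1.** *If $b>0$ is irrational and $U$ is closed at $b$, then $d_b(U)=0$.*

*Proof.* For large $b$, two-sided cells correspond to irreducible representations, and Lusztig's function $\mathbf a$ increases strictly down the cell order [BI, Bon, GI]. On the cell of $x$ we have $\kappa_b=2(\mathbf a(x)-\mathbf a(xw_0))$. Multiplication by $w_0$ reverses the order, so the lemma holds for large $b$.

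Now decrease $b$. It suffices to cross a rational value $b_0$ which is an integer or at which two distinct functions $\kappa_b(E)$ meet. Let $t$ generate the monomials of degree zero at $b_0$.

A set closed just below $b_0$ has the form $U'=U_0\cup V'$. Here $U_0=\{\kappa_{b_0}>\kappa\}$ and $V'\subset V=\{\kappa_{b_0}=\kappa\}$ for some $\kappa$. The sets
$$U_0,\qquad U=U_0\cup(V\setminus V'),\qquad U_1=U_0\cup V$$
are closed just above $b_0$, where the lemma is assumed to hold.

Localize at a prime which is a polynomial in $t$. The element $T_{w_0}^2$ splits the algebra according to the value of $\kappa_{b_0}$. The prime therefore divides neither $\Delta_{U_0}$ nor $\Delta_{U_1}$. It divides $\Delta_U$ and $\Delta_{U'}$ equally often, because orthogonal complements in a unimodular lattice have the same discriminant. Hence, near $b_0$, we have $d_b(U_0)=d_b(U_1)=0$, and $d_b(U')-d_b(U)$ is linear.

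At any other prime, $\mathfrak i_{U_1}/\mathfrak i_{U_0}$ splits into eigenspaces of $T_{w_0}^2$, since the ratios of its eigenvalues are powers of $t$. Each eigenspace is the direct sum of its isotypic parts. Indeed, just above $b_0$, any subset of its constituents can be adjoined to the set of those with larger $\kappa_b$ to give a closed set.

It follows that the determinant $f$ of $\mathfrak i_U+\mathfrak i_{U'}$ in $\mathfrak i_{U_1}$ involves only $t$. It is bar-invariant up to sign, so $\deg f=k|b-b_0|$ for some $k$. Orthogonality gives $\Delta_U\Delta_{U'}=f^2\Delta_{U_0}\Delta_{U_1}$, and hence
$$d_b(U')+d_b(U)=k|b-b_0|.$$
Above $b_0$ we have $d_b(U)=0$. So the linear function $d_b(U')-d_b(U)$ equals $k(b-b_0)$. Adding the two identities gives $d_b(U')=0$ below $b_0$. ∎

### 7.3. Proof of Proposition 5.4

First take $b\in(r,r+1)$ irrational, and suppose $x\le_{LR}y$. By linearity of $d_b$, the ideals spanned by Kazhdan–Lusztig elements are the same for all such $b$. Lemma 7.1 and (7.1) show that the sum of contents of $\alpha^r(x)$ is at most that of $\alpha^r(y)$.

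Multiply $x$ and $y$ by the longest element of $(S_k)^m$, inside $B_j\times(S_k)^m\subset B_{j+km}$. The relation $\le_{LR}$ persists, and both shapes gain $2m$ boxes in each of their first $k$ rows. Comparing contents as $m\to\infty$ gives $g_k(\alpha^r(x))\le g_k(\alpha^r(y))$.

Thus $X=\{x:\alpha^r(x)\le\alpha\}$ indexes a Kazhdan–Lusztig basis of $\mathfrak i_U$, where $U=\{E_\beta:\beta\le\alpha\}$. By triangular elimination, this ideal has a unique basis of the form
$$T_x+\sum_{y<x,\ y\notin X}a_{yx}T_y\qquad(x\in X).$$
The $a_{yx}$ do not depend on $b$. They have negative degree for every irrational $b\in(r,r+1)$, and hence for every $b$ in that interval.

Finally, specialize at a rational $b$. The quotient by $\mathfrak i_U$ is free on the $T_y$ with $y\notin X$, and its bar involution is unitriangular. For $x\in X$, the image of $C_x$ is bar-invariant and has negative degree, so it is zero. These $C_x$ therefore span the specialized ideal. ∎

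## References

[BGIL] C. Bonnafé, M. Geck, L. Iancu, T. Lam, *On domino insertion and Kazhdan–Lusztig cells in type $B_n$*, Progr. Math. 284 (2010).

[BI] C. Bonnafé, L. Iancu, *Left cells in type $B_n$ with unequal parameters*, Represent. Theory 7 (2003).

[BK] C. Bushnell, P. Kutzko, *Smooth representations of reductive $p$-adic groups: structure theory via types*, Proc. London Math. Soc. 77 (1998).

[BO] R. Bezrukavnikov, V. Ostrik, *On tensor categories attached to cells in affine Weyl groups II*, Adv. Stud. Pure Math. 40 (2004).

[Bon] C. Bonnafé, *Two-sided cells in type $B$ (asymptotic case)*, J. Algebra 304 (2006).

[CPY] M. Chmutov, P. Pylyavskyy, E. Yudovina, *Matrix-ball construction of affine Robinson–Schensted correspondence*, Selecta Math. 24 (2018).

[Gec] M. Geck, *Constructible characters, leading coefficients and left cells for finite Coxeter groups with unequal parameters*, Represent. Theory 6 (2002).

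[GI] M. Geck, L. Iancu, *Lusztig's $a$-function in type $B_n$ in the asymptotic case*, Nagoya Math. J. 182 (2006).

[GP] J. Guilhot, J. Parkinson, *Balanced representations, the asymptotic Plancherel formula, and Lusztig's conjectures for $\tilde C_2$*, arXiv:1803.11067.

[Gui] J. Guilhot, *Kazhdan–Lusztig cells in affine Weyl groups of rank 2*, IMRN (2010).

[Jan] J. C. Jantzen, *Darstellungen halbeinfacher algebraischer Gruppen und zugeordnete kontravariante Formen*, Bonner Math. Schriften 67 (1973).

[Kim] D. Kim, *On the affine Schützenberger involution*, arXiv:1804.05636.

[KP] D. Kim, P. Pylyavskyy, *Asymptotic Hecke algebras and Lusztig–Vogan bijection via affine matrix-ball construction*, IMRN (2023).

[Lus85] G. Lusztig, *The two-sided cells of the affine Weyl group of type $\tilde A_n$*, MSRI Publ. 4 (1985).

[Lus87] G. Lusztig, *Cells in affine Weyl groups II*, J. Algebra 109 (1987).

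[Lus03] G. Lusztig, *Hecke algebras with unequal parameters*, CRM Monograph Series 18 (2003).

[Opd] E. Opdam, *On the spectral decomposition of affine Hecke algebras*, J. Inst. Math. Jussieu 3 (2004).

[OS] E. Opdam, M. Solleveld, *Discrete series characters for affine Hecke algebras and their formal degrees*, Acta Math. 205 (2010).

[Pie] T. Pietraho, *A relation for domino Robinson–Schensted algorithms*, Ann. Comb. 13 (2010).

[Rou] R. Rouquier, *Familles et blocs d'algèbres de Hecke*, C. R. Acad. Sci. Paris 329 (1999).

[Shi] J.-Y. Shi, *The Kazhdan–Lusztig cells in certain affine Weyl groups*, Lecture Notes in Math. 1179 (1986).

[TV] D. Treumann, A. Venkatesh, *Functoriality, Smith theory, and the Brauer homomorphism*, Ann. of Math. 183 (2016).

[Xi] N. Xi, *The based ring of two-sided cells of affine Weyl groups of type $\tilde A_{n-1}$*, Mem. Amer. Math. Soc. 157 (2002).
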